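\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bz}{{\boldsymbol{\zeta}}}
\newcommand{\bet}{{\boldsymbol{\eta}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Gal}{\mathrm{Gal}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{propo}[thm]{Proposition}

\begin{document}

\title[Torsion points near arbitrary divisors]{Torsion points near arbitrary divisors\\ and the uniform $abc$ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

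\begin{abstract}
Assuming the uniform $abc$ conjecture, we prove that the averages of $\log|P|$ over strict sequences of Galois orbits of torsion points of $\Gm^d$ converge to the Mahler measure, for every non-zero Laurent polynomial $P$ with algebraic coefficients. No atorality is required. A weak form of the same hypothesis yields Ih's conjecture for all tori, with a nearly optimal dependence on the set of primes. The full hypothesis also yields logarithmic equidistribution of division points on every abelian variety, and Ih's conjecture for abelian varieties with large Galois image.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Fix $d\ge1$ and regard $\Qbar$ as a subfield of $\C$. For a torsion point $\bz\in\Gm^d(\C)$, let $\delta(\bz)$ be the least maximum-norm $|u|$ of a non-zero $u\in\Z^d$ with $\bz^u=1$. The Mahler measure $m(P)$ of a non-zero Laurent polynomial $P$ is the mean of $\log|P|$ over the compact torus $(S^1)^d$.

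Dimitrov and Habegger \cite{DH} showed that the mean of $\log|P|$ over the Galois orbit of $\bz$ tends to $m(P)$ as $\delta(\bz)\to\infty$, provided $P$ has algebraic coefficients and is \emph{essentially atoral}. The latter means that the zeros of $P$ on $(S^1)^d$ are covered by finitely many proper torsion cosets and subvarieties of codimension at least $2$. Their Conjecture~1.3 predicts that this condition is superfluous, and they point to $X_1+X_1^{-1}+X_2+X_2^{-1}-3$ as an open case.

We were not able to prove this unconditionally. We show instead that the convergence, and the integrality statements that motivate it, follow from a standard conjecture. \emph{All results stated in this introduction are conditional.}

For a number field $F$ and $\gamma\in F\setminus\{0,1\}$, put
\[
\Delta(F)=\frac{\log|\mathrm{disc}\,F|}{[F:\Q]},\qquad
r_F(\gamma)=\frac1{[F:\Q]}\sum_{\mathfrak p}\log\mathrm N\mathfrak p ,
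\]
where $\mathfrak p$ runs over the primes of $F$ at which $\gamma$ or $1-\gamma$ is not a unit. Let $h$ be the absolute logarithmic Weil height. The following is the uniform $abc$ conjecture of Granville and Stark \cite{GS}.

\begin{conj}\label{conj:abc}
For every $\epsilon\in(0,1)$ there is $C(\epsilon)\ge1$ such that
\begin{equation}\label{eq:abc}
(1-\epsilon)h(\gamma)\le \Delta(F)+r_F(\gamma)+C(\epsilon)
\end{equation}
for all number fields $F$ and all $\gamma\in F\setminus\{0,1\}$.
\end{conj}

\begin{thm}\label{thm:torus}
Assume Conjecture \ref{conj:abc} and let $P\in\Qbar[X_1^{\pm1},\dots,X_d^{\pm1}]$ be non-zero. There is $\kappa>0$ such that, if $\delta(\bz)$ is large in terms of $P$, then $P$ vanishes at no conjugate of $\bz$ and
\[
\frac1{[\Q(\bz):\Q]}\sum_{\sigma\in\Gal(\Q(\bz)/\Q)}\log|P(\bz^\sigma)|
=m(P)+O_P\bigl(\epsilon+C(\epsilon)\delta(\bz)^{-\kappa}\bigr)
\]
for all $\epsilon\in(0,1)$. In particular, the left side tends to $m(P)$ as $\delta(\bz)\to\infty$.
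\end{thm}

If $C(\epsilon)$ is bounded by a polynomial in $1/\epsilon$, we also get the power saving asked for in \cite[Conjecture 1.3]{DH}.

For a finite subgroup $G\subset\Gm^d$, let $\delta(G)$ be the least $|u|$ with $u\in\Z^d\setminus\{0\}$ and $\bz^u=1$ for all $\bz\in G$. Let $\mu_N$ be the group of $N$-th roots of unity.

\begin{corol}\label{cor:groups}
Assume Conjecture \ref{conj:abc} and let $P$ be as above.
\begin{enumerate}
\item[(i)] As $\delta(G)\to\infty$ we have
\[
\frac1{\#G}\sum_{\bz\in G,\ P(\bz)\ne0}\log|P(\bz)|\longrightarrow m(P).
\]
\item[(ii)] Let $\epsilon>0$ and let $N$ be large in terms of $P$ and $\epsilon$. Then every $\bz\in\mu_N^d$ satisfies $P(\bz)=0$ or $|P(\bz)|\ge e^{-\epsilon\varphi(N)}$.
\end{enumerate}
\end{corol}

Part (i) is known unconditionally for atoral $P$, by Lind, Schmidt, and Verbitskiy \cite{LSV}, and for $G=\mu_N^d$, by Dimitrov \cite{Di}. Its validity for all integer polynomials is equivalent to a statement in dynamics: the periodic components of a Noetherian algebraic $\Z^d$-action of finite entropy grow at the rate given by the entropy. See the introduction of \cite{Di}. Unconditional lower bounds in the direction of (ii) allow exceptional points or exceptional orders \cite{Di,Ha2,Ch}.

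The closest earlier result is due to Cheng \cite{Ch}. He deduced from Conjecture~\ref{conj:abc} that a sum of a fixed number of distinct roots of unity of large prime order $p$ has modulus at least $e^{-o(p)}$. Our argument for tori has the same core as his, as we explain below.

Our next result needs a further construction. On an abelian variety, a single Galois orbit can fill a positive proportion of the $N$-torsion. One exceptional point could therefore spoil even the average over the full $N$-torsion.

\begin{thm}\label{thm:abelian}
Assume Conjecture \ref{conj:abc}. Let $A$ be an abelian variety of dimension $g\ge1$, let $\Theta$ be an effective divisor on $A$, and let $x_0$ be a point of $A$, all defined over $\Qbar$. Put $\lambda=-\log\|1_\Theta\|$ for a continuous metric on $\cO(\Theta)$ over $A(\C)$. Then
\[
\lim_{N\to\infty}\frac1{N^{2g}}\sum_{Nx=x_0,\ x\notin\Theta}\lambda(x)=\int_{A(\C)}\lambda\,d\mu ,
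\]
where $\mu$ is the Haar probability measure.
\end{thm}

\subsection{Ih's conjecture}

Ih conjectured that the torsion points which are $S$-integral with respect to an effective divisor are not Zariski dense, unless all components of the divisor are torsion cosets. Baker, Ih, and Rumely \cite{BIR} proved this for $\Gm$ and for elliptic curves. Corollary 1.4 of \cite{DH} treats units and essentially atoral divisors of $\Gm^d$. De Jong, Looper, and Shokrieh \cite{JLoS} proved an analogue for abelian varieties over global function fields. They identify archimedean logarithmic equidistribution as the missing step over number fields; see also \cite{JLaS}.

For tori we need only the \emph{weak form} of Conjecture \ref{conj:abc}, which asserts \eqref{eq:abc} for a single $\epsilon\in(0,1)$, however close to $1$. Given a finite set $S$ of prime numbers, we call a non-zero algebraic number an $S$-unit if it is a unit at all finite places not above $S$.

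\begin{thm}\label{thm:Ih}
Assume the weak form of Conjecture \ref{conj:abc}. Let $P\in\Qbar[X_1^{\pm1},\dots,X_d^{\pm1}]$ be non-zero, with zero set not a finite union of torsion cosets. For each $\epsilon>0$ there is $B=B(P,\epsilon)$ with the following property. If $S$ is a finite set of primes and $\bz$ is a torsion point such that $P(\bz)$ is an $S$-unit, then
\[
\delta(\bz)\le B\Bigl(1+\sum_{p\in S}\log p\Bigr)^{1+\epsilon}.
\]
In particular, Ih's conjecture holds for $\Gm^d$.
\end{thm}

No exponent below $1$ is possible. To see this, take $P=X-2$ and let $S$ consist of the prime divisors of $2^N-1$.

\begin{corol}\label{cor:IhA}
Assume Conjecture \ref{conj:abc}. Let $A$ be an abelian variety of dimension $g$ over a number field $k$, and let $S$ be a finite set of places of $k$ containing the infinite ones. Let $\Theta$ be an effective divisor on $A$ with a geometric component that is not a torsion coset.
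\begin{enumerate}
\item[(i)] Suppose $[k(x):k]\gg\mathrm{ord}(x)^{2g}$ for all torsion points $x$. Then the torsion points that are $S$-integral with respect to $\Theta$ are not Zariski dense.
\item[(ii)] Suppose $x_0\in A(k)$ generates a Zariski dense subgroup. Then the points of $\bigcup_{N\ge1}[N]^{-1}(x_0)$ that are $S$-integral with respect to $\Theta$ are not Zariski dense.
\end{enumerate}
\end{corol}

The hypothesis in (i) holds when the adelic Galois image is open in $\mathrm{GSp}_{2g}$. By Serre \cite{Se2}, this is so if $\mathrm{End}(A_{\Qbar})=\Z$ and $g$ is $2$, $6$, or odd. Part (ii) puts no condition on $A$. It belongs to the circle of conjectures of Grant and Ih \cite{GI} on integral division points.

\subsection{Overview of the proof}

The only obstacle to convergence is a torsion point lying extremely close to the divisor. We move such a point onto the divisor and then apply an isogeny. The result is an algebraic point of large height, very close to a fixed point of a fixed curve. Its field of definition has a discriminant too small to be compatible with \eqref{eq:abc}.

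\medskip
{\bf Tori (Sections \ref{sec:gon}--\ref{sec:Ih}).} Following Duke \cite{Du}, Habegger \cite{Ha1}, and \cite{DH}, we restrict $P$ to a one-dimensional torsion coset through $\bz$. We then apply \eqref{eq:abc} to large powers of the roots of the resulting polynomial, and bound the discriminant by Mahler's inequality. For prime order, this combination appears in \cite{Ch}.

To reach arbitrary orders and polynomials, we cut the Galois orbit into pieces, each of which almost fills a coset of some $\mu_n$. We also prove uniform integrability rather than convergence, as this property is suited to induction on $d$. One application of Minkowski's first theorem then takes the place of the slope filtration in \cite{DH}.

\medskip
{\bf Abelian varieties (Sections \ref{sec:curve} and \ref{sec:endgame}).} Here there may be no one-dimensional subgroups. We fix a curve $Y$ through $x_0$ and intersect $\Theta$ with $[N]^{-1}Y$. The discriminants of the intersection points are no longer negligible. However, Lemma~\ref{lem:disc} shows unconditionally that they are bounded, up to a small error, by the height of their images in $Y$ relative to the canonical divisor. So these points are already extremal for Vojta's height inequality on $Y$, which leaves them no room to approach $x_0$. That inequality follows from \eqref{eq:abc} by the method of Elkies \cite{El}.

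\subsection{Final remarks}

Our fields have unbounded degree, so the uniformity in Conjecture~\ref{conj:abc} is essential to the argument. OpenAI has announced proofs of the $abc$ conjecture over a fixed number field and of Vojta's conjecture; see \cite{OAI}. We know of no version that is uniform in the degree, and we do not use these results.

For $\Gm^d$ the discriminant term has much room to spare. The proofs still work if $\Delta(F)$ is replaced by $\exp(\Delta(F)/(3d))$ in \eqref{eq:abc}. For abelian varieties the coefficient $1$ of $\Delta(F)$ matters. Even conditionally, we do not obtain Ih's conjecture for abelian varieties with small Galois image.

\section{Notation and preliminaries}\label{sec:notation}

We write $x_+=\max\{x,0\}$. For $t\in\Gm$ and $a\in\Z^d$ we put $t^a=(t^{a_1},\dots,t^{a_d})$. For $\alpha\in\Qbar^\times$ and $T\ge0$ we define the \emph{tail}
\[
\tau(\alpha,T)=\mathbb E_\sigma\bigl(-\log|\sigma\alpha|-T\bigr)_+ ,
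\]
where $\mathbb E_\sigma$ is the mean over $\Gal(\Qbar/\Q)$. Clearly
\begin{equation}\label{eq:tail}
\tau(\alpha,T)\le h(\alpha),\qquad \tau(\alpha\beta,T)\le\tau(\alpha,T/2)+\tau(\beta,T/2).
\end{equation}

Let $v$ be a place of a number field $k$. We let $|\cdot|_v$ extend the usual or a $p$-adic absolute value of $\Q$, and put $w_v=[k_v:\Q_v]/[k:\Q]$. We fix a $k$-embedding of $\Qbar$ into the completed algebraic closure $\C_v$ of $k_v$. If $f_v$ is a function of $\C_v$-points and $x$ is an algebraic point, then $\langle f_v\rangle(x)$ denotes the mean of $f_v$ over the conjugates of $x$ over $k$. We refer to \cite{BG} for heights, Weil functions, and adelic metrics.

We use three standard facts on discriminants. First, $\Delta(FF')\le\Delta(F)+\Delta(F')$. Second, a prime $p$ contributes at most $\log p+\log[F:\Q]$ to $\Delta(F)$, by \cite[Chapter III, \S6]{Se1}. Third, if $F=F_0(z)$ has degree $e$ over $F_0$, then
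\begin{equation}\label{eq:silverman}
\Delta(F)\le\Delta(F_0)+\log e+2(e-1)h(z).
\end{equation}
This is Silverman's relative version \cite[Theorem 2]{Si} of Mahler's inequality.

\begin{lemma}\label{lem:power}
Suppose \eqref{eq:abc} holds for $\epsilon$. Let $z\in F^\times$, let $\omega\in F$ be a root of unity, and suppose $n\ge1$ and $\gamma=\omega z^n\ne1$. Then
\[
\tau(1-\gamma,0)\le(\epsilon n+2)h(z)+\Delta(F)+C(\epsilon)+\log2 .
\]
\end{lemma}

\begin{proof}
The primes at which $z$ is not a unit contribute at most $2h(z)$ to $r_F(\gamma)$. The others contribute at most
\[
\sum_{v\nmid\infty}w_v\log^+|1-\gamma|_v^{-1}=h(1-\gamma)-\tau(1-\gamma,0)\le h(\gamma)+\log2-\tau(1-\gamma,0),
\]
where $v$ runs over places of $F$. Insert this into \eqref{eq:abc} and use $h(\gamma)=nh(z)$.
\end{proof}

The next lemma is due in substance to Elkies \cite{El} and van Frankenhuysen \cite{vF}. We include the proof to exhibit the uniformity in $F$.

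\begin{lemma}\label{lem:vojta}
Assume Conjecture \ref{conj:abc}. Let $Y$ be a smooth, projective, geometrically connected curve over a number field $k$. Let $h_K$ be a height for its canonical divisor $K_Y$, and let $h_Y\ge0$ be an ample height. Let $o\in Y(k)$, let $v$ be a place of $k$, and let $\lambda_{o,v}\ge0$ be a local Weil function for $o$. For each $\epsilon>0$ there is a constant $C$ such that
\[
w_v\langle\lambda_{o,v}\rangle(q)+h_K(q)\le\Delta(F)+\epsilon h_Y(q)+C
\]
for all finite extensions $F/k$ and all $q\in Y(F)\setminus\{o\}$.
\end{lemma}

\begin{proof}
Belyi's theorem gives a finite map $f:Y\to\mathbb P^1$, unramified outside $\{0,1,\infty\}$, with $f(o)\in\{0,1,\infty\}$. Adjoining a field of definition of $f$ changes $\Delta(F)$ by $O(1)$. So we may enlarge $k$, provided we treat all places above $v$ together.

Let $R$ be the reduced preimage of $\{0,1,\infty\}$. By the Hurwitz formula, $K_Y+R\sim f^*\cO(1)$. The finitely many points of $R\setminus\{o\}$ are absorbed in $C$, so let $q\notin R$. Choose a finite set $S$ of places, containing the infinite ones and those above $v$, outside of which $Y$, $f$, and $R$ have good reduction.

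Write $h_R=m_S+N_S$, separating the places in $S$ from the others. If $f(q)$ meets $\{0,1,\infty\}$ at a prime of $F$ not above $S$, then $q$ meets $R$ there. Hence $r_F(f(q))\le N_S(q)+O(1)$. We also have
\[
h(f(q))=h_K(q)+m_S(q)+N_S(q)+O(1).
\]
So \eqref{eq:abc}, applied with $\epsilon'$, gives
\[
m_S(q)+h_K(q)\le\Delta(F)+\epsilon'h(f(q))+O_{\epsilon'}(1).
\]
The lemma follows because $o\in R$ and $h(f(q))\ll1+h_Y(q)$.
\end{proof}

\section{Geometry of numbers}\label{sec:gon}

Fix a number field $k\subset\C$. In Sections \ref{sec:gon}--\ref{sec:Ih}, the symbol $o(1)$ denotes a quantity that tends to $0$ as $N\to\infty$, uniformly in the point $\bz$ of order $N$.

\begin{propo}\label{prop:gon}
Let $\bz\in\Gm^d$ have large order $N$. There exist a primitive vector $a\in\Z^d$, a torsion point $\bet$, a root of unity $\xi$, a divisor $n$ of $N$, and a field $k\subset F_0\subset k(\bz)$ with the following properties.
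\begin{enumerate}
\item[(i)] We have $\bz=\bet\,\xi^a$. Both $\bet$ and $\xi^n$ are defined over $F_0$.
\item[(ii)] We have $n\ge|a|N^{1/d-o(1)}$.
\item[(iii)] There is a set $\cP$ of prime divisors of $n$ with $\sum_{p\in\cP}1/p=o(1)$, and for each $p\in\cP$ a coset of $\mu_{n/p}$ in $\xi\mu_n$, such that every element of $\xi\mu_n$ outside these cosets is conjugate to $\xi$ over $F_0$.
\end{enumerate}
\end{propo}

\begin{proof}
The vectors $b\in\Z^d$ with $(e^{2\pi i/N})^b\in\langle\bz\rangle$ form a lattice of index $N^{d-1}$. By Minkowski's theorem it contains some $b\ne0$ with $|b|\le N^{1-1/d}$. Write $b=b_0a$ with $a$ primitive and $b_0\ge1$.

The subtorus $H=\{t^a:t\in\Gm\}$ contains $(e^{2\pi i/N})^b$, an element of $\langle\bz\rangle$ of order at least $N/b_0$. So the order $E$ of $\bz$ modulo $H$ is at most $b_0$, and $E|a|\le N^{1-1/d}$. Choosing a complement to $H$, we get $\bz=\bet\,\xi^a$ with $\bet$ of order $E$ and $\xi^N=1$.

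Let $f$ be the conductor of the maximal abelian subfield of $k$. Put $y=\log N/\log\log N$ and
\[
M=\gcd\Bigl(N,\ f\prod_{p\le y}p\Bigr),\qquad N'=\mathrm{lcm}(E,M),\qquad n=N/N',\qquad F_0=k(\mu_{N'}).
\]
Then (i) holds. By Chebyshev's estimate $M=N^{o(1)}$, so (ii) follows from $n\ge N/(EM)$.

Let $\cP$ be the set of primes dividing $N$ but not $N'$. They divide $n$ and exceed $y$. At most $\log N/\log\log N$ of them exceed $\log N$. So Mertens' theorem gives
\[
\sum_{p\in\cP}\frac1p\le\sum_{y<p\le\log N}\frac1p+\frac1{\log\log N}=o(1).
\]

The point $\bz^{N'}=(\xi^{N'})^a$ has order $n$. Hence $j\mapsto\xi^{1+jN'}$ is a bijection $\Z/n\Z\to\xi\mu_n$. We have $k\cap\Q(\mu_N)\subset\Q(\mu_{N'})$ because $\gcd(N,f)$ divides $N'$. Therefore $\xi^{1+jN'}$ is conjugate to $\xi$ over $F_0$ whenever $1+jN'$ is prime to $N$. Otherwise some $p\in\cP$ divides $1+jN'$. This confines $j$ to one class modulo $p$, whose image is a coset of $\mu_{n/p}$.
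\end{proof}

Now let $P\in k[X_1^{\pm1},\dots,X_d^{\pm1}]$ have $\nu$ terms, and suppose $P(\bz)\ne0$. Write
\begin{equation}\label{eq:Q}
P(\bet\,t^a)=c\,t^l\,Q(t),\qquad Q=\prod_{i=1}^D(t-z_i)\in F_0[t],\qquad c\ne0,\quad Q(0)\ne0 .
\end{equation}
The polynomial $Q$ has at most $\nu$ terms. We put
\[
F_i=F_0(z_i),\qquad\gamma_i=(z_i/\xi)^n\in F_i .
\]
Implied constants in Sections \ref{sec:gon}--\ref{sec:Ih} may depend on $P$ and $k$.

\begin{lemma}\label{lem:roots}
We have $D\ll|a|$, $\sum_ih(z_i)\ll1$, and $\Delta(F_i)\le2\log N+O(1)$.
\end{lemma}

\begin{proof}
The first bound is clear. The coefficients of $cQ$ are sums of at most $\nu$ coefficients of $P$, each multiplied by a root of unity. So the projective heights satisfy $h(Q)\le h(P)+\log\nu$. By the Gauss Lemma and Jensen's formula, $\sum_ih(z_i)\le h(Q)+\log\nu$.

All conjugates of $z_i$ over $F_0$ are roots of $Q$. Thus $[F_i:F_0]h(z_i)\ll1$ and $[F_i:F_0]\le D\ll N$. As $\Delta(F_0)\le\Delta(k)+\log N$, the last bound follows from \eqref{eq:silverman}.
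\end{proof}

\section{Averages over roots of unity}\label{sec:averages}

\subsection{A univariate estimate}

The following lemma involves no arithmetic.

\begin{lemma}\label{lem:circle}
Let $Q=\prod_{i=1}^D(t-z_i)\in\C[t]$ have at most $\nu$ terms. Let $|\xi|=1$, $n\ge1$, and $\gamma_i=(z_i/\xi)^n$. For $T\ge0$ we have
\[
\sum_{\substack{x\in\xi\mu_n\\Q(x)\ne0}}\bigl(-\log|Q(x)|-T\bigr)_+
\le\sum_{\gamma_i\ne1}\log^+\frac1{|1-\gamma_i|}+O_\nu\bigl(ne^{-T/\nu}+D\log2n\bigr).
\]
\end{lemma}

\begin{proof}
Let $x$ occur in the sum, and let $x'$ lie on the arc of $S^1$ of length $2\pi/n$ centred at $x$. Then $|x'-z_i|\le|x-z_i|+\pi/n$, so
\[
\bigl(-\log|Q(x)|-T\bigr)_+\le\bigl(-\log|Q(x')|-T\bigr)_++\sum_i\log\Bigl(1+\frac{\pi}{n|x-z_i|}\Bigr).
\]
We average over $x'$ and sum over $x$. Since $Q$ is monic, Lawton's estimate \cite[Theorem 1]{Law} shows that $\{x'\in S^1:|Q(x')|<e^{-u}\}$ has measure $O_\nu(e^{-u/\nu})$ for $u\ge0$. The arcs do not overlap, so the first terms contribute $O_\nu(ne^{-T/\nu})$.

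Fix $i$ and order the points of $\xi\mu_n$ by their distance to $z_i$. For $j\ge2$, the $j$-th point is at distance $\gg j/n$. These points contribute $O(\log2n)$. Let $x$ be the nearest point. If $\gamma_i=1$, then $x=z_i$ is omitted from the sum. If $n|x-z_i|\ge1$, it contributes $O(1)$. In the remaining case
\[
0<|1-\gamma_i|=|1-(z_i/x)^n|\le3n|x-z_i| ,
\]
so it contributes at most $\log^+|1-\gamma_i|^{-1}+O(1)$.
\end{proof}

\subsection{Uniform integrability}

\begin{propo}\label{prop:UI}
Assume Conjecture \ref{conj:abc}. For each non-zero $P\in k[X_1^{\pm1},\dots,X_d^{\pm1}]$ there is $\kappa>0$ such that
\[
\tau(P(\bz),T)\ll e^{-\kappa T}+\epsilon+C(\epsilon)\delta(\bz)^{-\kappa}
\]
for all $T\ge0$, all $\epsilon\in(0,1)$, and all torsion points $\bz$ with $P(\bz)\ne0$.
\end{propo}

\begin{proof}
We use induction on $d$. Monomials, which include the case $d=0$, satisfy $\tau(P(\bz),T)\ll e^{-T}$. In general $\tau(P(\bz),T)\le h(P(\bz))\ll1$, so we may assume that $\delta(\bz)$ is large. Then so is the order $N\ge\delta(\bz)$, and \eqref{eq:Q} is available. By \eqref{eq:tail}, it suffices to bound the tails of $c$ and of $Q(\xi)$.

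Let $P'$ be the sum of the terms of $P$ whose exponent $u$ satisfies $\langle a,u\rangle=l+D$. Then $c\,\xi^{l+D}=P'(\bz)$. There are finitely many possibilities for $P'$, and its exponents lie in an affine hyperplane. So $P'$ is a monomial times a Laurent polynomial in $X^{u_1},\dots,X^{u_{d'}}$, where $d'<d$ and the $u_j$ are linearly independent and depend only on $P'$. If $d'\ge1$, the point $\bz'=(\bz^{u_1},\dots,\bz^{u_{d'}})$ has $\delta(\bz')\gg\delta(\bz)$. The induction hypothesis therefore bounds $\tau(c,T)$.

The conjugates of $\xi$ over $F_0$ lie in $\xi\mu_n$, and $Q$ vanishes at none of them. By Proposition \ref{prop:gon}(iii) there are at least $n/2$ of them. Hence
\[
\tau(Q(\xi),T)\le\frac2n\sum_{\substack{x\in\xi\mu_n\\Q(x)\ne0}}\tau(Q(x),T).
\]
Apply Lemma \ref{lem:circle} to $\sigma Q$ and $\sigma\xi$, and take the mean over $\sigma$. This yields
\[
\tau(Q(\xi),T)\ll e^{-T/\nu}+\frac{D\log N}n+\frac1n\sum_{\gamma_i\ne1}\tau(1-\gamma_i,0).
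\]
By Lemmas \ref{lem:power} and \ref{lem:roots}, the last sum is $\ll\epsilon n+D(\log N+C(\epsilon))$. Finally, Proposition~\ref{prop:gon}(ii) gives
\[
\frac{D\log N}{n}\ll N^{-1/(2d)}\le\delta(\bz)^{-1/(2d)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Non-vanishing follows from Laurent's theorem \cite{La}. Let $k$ contain the coefficients of $P$, and write
\[
\log|P|=\psi_T-\bigl(-\log|P|-T\bigr)_+,\qquad\psi_T=\max\{\log|P|,-T\}.
\]
The function $\psi_T$ has Lipschitz constant $O(e^T)$ on $(S^1)^d$. Its integral is $m(P)+O(e^{-\kappa'T})$ for some $\kappa'>0$, by \cite[Lemma 7.6]{DH}. The orbit of $\bz$ has discrepancy $O(\delta(\bz)^{-1/3})$, by \cite[Proposition 3.3]{DH}. So by \cite[Proposition 7.1]{DH}, the mean of $\psi_T$ over the orbit differs from its integral by $O(e^T\delta(\bz)^{-1/(3d+3)})$.

The orbit splits into orbits over $k$. On the one containing $\bz^\sigma$, the mean of $(-\log|P|-T)_+$ is at most $[k:\Q]\,\tau(P(\bz^\sigma),T)$. We conclude by applying Proposition~\ref{prop:UI} with $T=(\log\delta(\bz))/(6d+6)$.
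\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
For (i) we argue as in \cite[Appendix B]{DH}. Fix a large $B$. By \cite[Lemma B.2]{DH}, the proportion of $\bz\in G$ with $\delta(\bz)\le B$ is at most $3^dB^{d+1}/\delta(G)$. On any orbit over $k$ where $P\ne0$, the mean of $\bigl|\log|P|\bigr|$ is at most $2[k:\Q]h(P(\bz))\ll1$. So these points are negligible as $\delta(G)\to\infty$. Apply Theorem~\ref{thm:torus} to the remaining orbits, and let $B\to\infty$.

For (ii) we use induction on $d$, the case $d=0$ being trivial. Consider a sequence of counterexamples with $N\to\infty$. We have
\[
-\log|P(\bz)|\le T+[k:\Q]\,\varphi(N)\,\tau(P(\bz),T)
\]
for all $T\ge0$. So Proposition \ref{prop:UI} shows that $\delta(\bz)$ is bounded along the sequence. Pass to a subsequence and make a monomial change of coordinates, so that the first coordinate of $\bz$ is constant. Substituting this constant into $P$ contradicts the induction hypothesis.
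\end{proof}

\section{Integral torsion points on tori}\label{sec:Ih}

We first show that $Q$ has a root whose height is not too small.

\begin{lemma}\label{lem:bigroot}
Suppose that $P$ is irreducible over $\Qbar$, that its zero set is not a torsion coset, and that its exponents affinely span $\R^d$. If $\delta(\bz)$ is large, then some root of $Q$ in \eqref{eq:Q} has $h(z_i)\gg1/|a|$.
\end{lemma}

\begin{proof}
By Laurent's theorem, no non-empty subsum of $P$ vanishes at $\bz$. So $D$ is the maximum of $\langle a,u-u'\rangle$ over pairs of exponents of $P$, and hence $D\gg|a|$. A non-zero root of a polynomial with at most $\nu$ terms has multiplicity less than $\nu$. Thus $Q$ has $\gg|a|$ distinct roots.

By Zhang's theorem \cite{Zh1}, there is $c_0>0$ such that the zeros $x$ of $P$ with $\sum_jh(x_j)<c_0$ lie in finitely many torsion cosets contained in $\{P=0\}$. Each of these has codimension at least $2$. So each satisfies equations $x^u=x^{u'}=1$ with $u,u'$ linearly independent.

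Fix such a pair, and suppose $x=\bet\,t^a$ solves these equations for some $t$. If $\langle a,u\rangle=0$, then $\bz^u=1$, which is impossible for large $\delta(\bz)$. So the solutions $t$ form a coset of $\mu_b$, where $b=\gcd(\langle a,u\rangle,\langle a,u'\rangle)$. The non-zero vector
\[
u''=\frac{\langle a,u'\rangle}b\,u-\frac{\langle a,u\rangle}b\,u'
\]
is orthogonal to $a$, so $\bz^{u''}=x^{u''}=1$. Hence $\delta(\bz)\le|u''|\ll|a|/b$.

It follows that only $O(|a|/\delta(\bz))$ distinct roots $z$ of $Q$ have $\bet z^a$ in one of the torsion cosets. For large $\delta(\bz)$ some other root remains, and it satisfies $d|a|h(z)\ge c_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Ih}]
Factor $P$ into irreducibles over $\Qbar$, and add a fixed finite set to $S$ so that all factors have $S$-integral coefficients. Then each factor takes an $S$-unit value at $\bz$. We keep one factor whose zero set is not a torsion coset. After a monomial change of coordinates and multiplication by a monomial, we may discard variables until its exponents affinely span. The new torsion point has $\delta\gg\delta(\bz)$. So we may assume that $P$ is as in Lemma \ref{lem:bigroot} and that $\delta(\bz)$ is large.

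Let $z=z_i$ be the root given by that lemma. Write $F=F_i$, $\gamma=\gamma_i$, and $\Lambda=1+\sum_{p\in S}\log p$. By Proposition \ref{prop:gon}(ii),
\begin{equation}\label{eq:hlarge}
h(\gamma)=nh(z)\gg N^{1/d-o(1)}.
\end{equation}
In particular $\gamma\ne1$.

We now bound $r_F(\gamma)$. The primes above $S$ contribute at most $\Lambda$. Those at which $z$ is not a unit contribute at most $2h(z)\ll1$. Let $v$ be any other finite place, extended to $\Qbar$. Then
\[
|1-\gamma|_v=\prod_{x\in\xi\mu_n}|x-z|_v ,
\]
and all factors are at most $1$. If $x$ is conjugate to $\xi$ over $F_0$, then $P(\bet\,x^a)$ is a conjugate of $P(\bz)$, hence a unit at $v$. As $P(\bet z^a)=0$, this forces $|x-z|_v=1$.

By Proposition \ref{prop:gon}(iii), there are therefore roots of unity $\omega_p$, independent of $v$, with
\[
|1-\gamma|_v\ge\prod_{p\in\cP}|1-\omega_pz^{n/p}|_v .
\]
So these places contribute at most
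\[
\sum_{p\in\cP}h(1-\omega_pz^{n/p})\le\sum_{p\in\cP}\Bigl(\frac{h(\gamma)}p+\log2\Bigr)=o(1)\,h(\gamma)+O(\log N).
\]

Together with Lemma \ref{lem:roots}, the weak form of \eqref{eq:abc} gives $h(\gamma)\ll\Lambda+\log N$. By \eqref{eq:hlarge} we get $N^{1/d-o(1)}\ll\Lambda$. The lattice $\{u\in\Z^d:\bz^u=1\}$ has index $N$, so $\delta(\bz)\le N^{1/d}$ by Minkowski's theorem. This proves the bound. The points with bounded $\delta$ lie in finitely many proper algebraic subgroups.
\end{proof}

\section{An auxiliary curve}\label{sec:curve}

Nothing in this section depends on Conjecture \ref{conj:abc}. Let $A$ be an abelian variety of dimension $g$ over a number field $k$, and let $x_0\in A(k)$. Let $\cL$ be a symmetric very ample line bundle, with its canonical adelic metric and N\'eron--Tate height $\hat h$. Let $s$ be a non-zero section of $\cL$, and put
\[
\lambda_v=-\log\|s\|_v,\qquad\Sigma_N=\{x\in A(\Qbar):Nx=x_0\}.
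\]
We enlarge $k$ when convenient. Implied constants may depend on these data and on the curve constructed below, but not on $N$.

\subsection{Construction}

All abelian subvarieties of $A_{\Qbar}$ are defined over one number field. Choose an invariant vector field $\partial$ over $\Qbar$ whose coordinates, in a $k$-basis of the Lie algebra, are linearly independent over that field. It is tangent to no proper abelian subvariety, so its leaves are Zariski dense.

Let $s_0,\dots,s_m$ be a basis of $H^0(A,\cL)$. On the affine set $\{s_i\ne0\}$, the functions $\partial^j(s/s_i)$ with $j\ge0$ have no common zero, since $s$ would vanish on the leaf through such a point. By noetherianity there is $e_0\ge1$ such that, for every $i$,
\begin{equation}\label{eq:unitideal}
\text{the $\partial^j(s/s_i)$ with $0\le j\le e_0$ generate the unit ideal on $\{s_i\ne0\}$.}
\end{equation}

In suitable local coordinates at $x_0$, the formal leaf $x_0+\exp(t\partial)$ is the graph of $g-1$ power series. Truncating them after degree $e_0$ defines an algebraic curve that is smooth at $x_0$. Let $\iota:Y\to A$ be the normalization of its component through $x_0$, and let $o\in Y(k)$ lie above $x_0$. For a suitable local parameter $t$ at $o$ we have
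\begin{equation}\label{eq:osculate}
\iota=x_0+\exp\ell(t),\qquad\ell(t)\equiv t\partial\pmod{t^{e_0+1}} .
\end{equation}
We take $h_Y=\hat h\circ\iota$, and we define $h_K$ by an adelic metric on $K_Y$.

Consider
\[
Y_N=\{(y,q)\in A\times Y:Ny=\iota(q)\},
\]
an \'etale cover of $Y$ of degree $N^{2g}$. We pull back $\cL$ and $s$ by the first projection. Near a point $(x,o)$ with $x\in\Sigma_N$, the curve $Y_N$ is parametrized by
\begin{equation}\label{eq:param}
y=x+\exp(\ell(t)/N).
\end{equation}
By \eqref{eq:unitideal} and \eqref{eq:osculate}, the section $s$ vanishes to order at most $e_0$ there. Every component of $Y_N$ contains such a point, so $s$ has finitely many zeros on $Y_N$.

Let $Z_N$ be the set of zeros $(y,q)$ that have multiplicity at most $e_0$ and satisfy $q\ne o$. It is stable under $\Gal(\Qbar/k)$.

\begin{lemma}\label{lem:bezout}
We have $\#Z_N\ll N^{2g-2}$ and $\sum_{(y,q)\in Z_N}\hat h(y)\ll N^{2g-2}$.
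\end{lemma}

\begin{proof}
On $Y_N$, the metrized bundle $\cL^{\otimes N^2}$ is the pullback of $\iota^*\cL$. So $\cL$ has degree $N^{2g-2}\deg\iota^*\cL$ on $Y_N$, which gives the first bound. Likewise, its arithmetic self-intersection number on $Y_N$ is $N^{2g-4}$ times that of $\iota^*\cL$ on $Y$.

By the induction formula for heights \cite[Th\'eor\`eme 4.1]{CLT}, the sum of $\hat h(y)$ over all zeros of $s$, with multiplicity, equals this self-intersection number plus
\[
\sum_vw_v\int_{Y_{N,v}^{\mathrm{an}}}\log\|s\|_v\,c_1(\cL)_v .
\]
The measures are positive and have mass $O(N^{2g-2})$. The supremum of $\|s\|_v$ on $A$ is finite, and it is at most $1$ for almost all $v$. As $\hat h\ge0$, the second bound follows.
\end{proof}

\subsection{The discriminant}

The next lemma is a form of arithmetic adjunction on $Y_N$. What matters is that $h_K(q)$ appears with coefficient $1$, which reflects that $Y_N\to Y$ is \'etale.

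\begin{lemma}\label{lem:disc}
Let $(y,q)\in Z_N$ and $F=k(y,q)$. Then
\[
\Delta(F)\le h_K(q)+\hat h(y)+O\bigl((\log2N)^2\bigr).
\]
\end{lemma}

\begin{proof}
Let $e\le e_0$ be the multiplicity of the zero. The cotangent bundle of $Y_N$ is the pullback of $K_Y$. So the leading Taylor term of $s$ at $(y,q)$ is a non-zero $F$-rational element $\beta\in\cL_y\otimes K_{Y,q}^{\otimes e}$. Thus
\begin{equation}\label{eq:beta}
\hat h(y)+e\,h_K(q)=\sum_vw_v\bigl\langle-\log\|\beta\|_v\bigr\rangle(y,q).
\end{equation}
Fix a finite set $S_0$ of places, containing the infinite ones. We choose it so that outside $S_0$ the data $A,Y,\iota,\cL,s$ extend to smooth projective models which define the metrics. Call $v$ \emph{good} if $v\notin S_0$ and $v\nmid N$.

\smallskip
{\bf Step 1: Good places.} Here the model of $Y_N$ is finite \'etale over that of $Y$, so it is smooth and projective. Let $R$ be the ring of integers of the completed maximal unramified extension $k'$ of $k_v$. The completed local ring of the model over $R$, at the reduction of $(y,q)$, is $R[[u]]$. In a local frame of $\cL$, the section $s$ is a series $\phi\in R[[u]]$.

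The value $u_0=u(y,q)$ generates $k'(y,q)$ over $k'$, and its minimal polynomial $\pi\in R[u]$ is distinguished. The series $\phi$ vanishes to order $e$ at every root of $\pi$. By Weierstrass division, $\phi=\pi^e\psi$ with $\psi\in R[[u]]$. As $du$ has norm $1$, we get
\[
\|\beta\|_v=|\pi'(u_0)|_v^e\,|\psi(u_0)|_v\le|\pi'(u_0)|_v^e .
\]
Now $\pi'(u_0)$ lies in the different of $k'(u_0)/k'$. This different has the same absolute value as that of $k_v(y,q)/k_v$. The argument applies to every conjugate of $(y,q)$. So the good places contribute at least $e\Delta'$ to \eqref{eq:beta}, where $\Delta'$ is their contribution to $\Delta(F)-\Delta(k)$.

\smallskip
{\bf Step 2: The other places.} Cover $A\times Y$ by finitely many affine open sets $U$, on each of which $\cL$ has a frame $s_U$ and $K_Y$ has a frame $\omega$. Let $\partial_Y$ be the vector field dual to $\omega$. Write $d\iota(\partial_Y)=\sum_jb_j\partial_j$, where the $\partial_j$ form a basis of invariant vector fields on $A$. Then $\nabla=\partial_Y+N^{-1}\sum_jb_j\partial_j$ is tangent to $Y_N$, and
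\[
\beta=\frac1{e!}\,\nabla^e(s/s_U)(y,q)\cdot s_U\otimes\omega^{\otimes e}.
\]
The scalar factor is a polynomial in $1/N$ of degree at most $e$. Its coefficients are the values of finitely many regular functions on $U$ that do not depend on $N$.

Since $A\times Y$ is projective, there are constants $C_v\ge1$, almost all equal to $1$, with the following property \cite[\S2.6]{BG}. Every $\C_v$-point lies in some $U$ for which these functions and the norms of the frames are at most $C_v$ at that point. Hence
\[
\|\beta\|_v\le C_v'\max\{1,|N|_v^{-1}\}^{e},
\]
with $C_v'=1$ for almost all $v$. So the places that are not good contribute at least $-O(\log2N)$ to \eqref{eq:beta}.

\smallskip
{\bf Step 3: Conclusion.} Dividing \eqref{eq:beta} by $e$, we obtain
\[
\Delta'\le h_K(q)+\hat h(y)+O(\log2N).
\]
The finite places that are not good lie above $O(\log2N)$ prime numbers. By Lemma~\ref{lem:bezout} we have $[F:\Q]\ll N^{2g-2}$. So each of these primes contributes $O(\log2N)$ to $\Delta(F)$, by the bound recalled in Section \ref{sec:notation}.
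\end{proof}

\subsection{Moving onto the divisor}

\begin{lemma}\label{lem:move}
Fix a place $v$ and a local Weil function $\lambda_{o,v}\ge0$ for $o$. There is a constant $C$ with the following property. To each $x\in\Sigma_N$ with
\[
C(1+\log^+|N|_v)\le\lambda_v(x)<\infty
\]
we can attach a point $(y,q)\in Z_N$ with $\lambda_v(x)\le C\lambda_{o,v}(q)$, and distinct $x$ receive distinct points.
\end{lemma}

\begin{proof}
Choose $i$ with $\|s_i(x)\|_v$ maximal. The function $s/s_i$ is analytic and bounded on the translate by $x$ of a small polydisc about the origin. Both the polydisc and the bound are independent of $x$.

Put $N_v=1$ if $v$ is infinite, and $N_v=N$ otherwise. Substitute $t=bN_vu$ into \eqref{eq:param}, where $b\in k^\times$ is a constant with $|b|_v$ small. Then $s/s_i$ becomes a uniformly bounded analytic function on $|u|_v\le1$. After scaling by a constant, it is a series
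\[
f=\sum_{j\ge0}c_ju^j,\qquad|c_j|_v\le1,\qquad|c_0|_v\asymp e^{-\lambda_v(x)} .
\]
By \eqref{eq:osculate}, for $j\le e_0$ the coefficient $c_j$ is a fixed non-zero multiple of $(N_v/N)^j\,\partial^j(s/s_i)(x)$. The coordinates $s_{i'}/s_i$ are bounded at $x$, so \eqref{eq:unitideal} gives
\[
\vartheta:=\max_{j\le e_0}|c_j|_v\gg\max\{1,|N|_v\}^{-e_0}.
\]

Choose $\rho\in\C_v$ with $\rho^{e_0+1}=c_0$. By taking $C$ large, we make $|\rho|_v/\vartheta$ as small as we please. In particular, the maximum $\vartheta$ is attained at some $j\ge1$. The polynomial
\[
f_0(u)=\sum_{j=1}^{e_0}c_j(\rho u)^j
\]
vanishes at $0$, and its largest coefficient has absolute value $|f_0|\ge\vartheta|\rho|_v^{e_0}$. On $|u|_v\le1$ we have
\[
|f(\rho u)-f_0(u)|_v\le3|\rho|_v^{e_0+1}\le3(|\rho|_v/\vartheta)\,|f_0| .
\]

If $v$ is infinite, compactness gives a circle $|u|=r\in[1/2,1]$ on which $|f_0(u)|\gg_{e_0}|f_0|$. By Rouch\'e's theorem, $f(\rho u)$ has between $1$ and $e_0$ zeros inside it, counted with multiplicity. If $v$ is finite, the Newton polygon gives the same conclusion for the closed unit disc.

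Such a zero is not $0$, because $c_0\ne0$. It thus defines a point $(y,q)\in Z_N$ with $|t(q)|_v\le|\rho|_v$. Hence
\[
\lambda_{o,v}(q)\ge\frac{\lambda_v(x)}{e_0+1}-O(1),
\]
which gives the inequality for large $C$. Finally, \eqref{eq:param} recovers $x$ from $(y,q)$.
\end{proof}

\section{Endgame}\label{sec:endgame}

\begin{propo}\label{prop:UIA}
Assume Conjecture \ref{conj:abc}. Let $\Theta$ be an effective divisor on $A$, let $v$ be a place of $k$, and let $\lambda_{\Theta,v}$ be a local Weil function. Then
\[
\lim_{T\to\infty}\ \limsup_{N\to\infty}\ \frac1{N^{2g}}\sum_{x\in\Sigma_N\setminus\Theta}\bigl(\lambda_{\Theta,v}(x)-T\bigr)_+=0 .
\]
\end{propo}

\begin{proof}
Choose $\cL$ so that $\cL(-\Theta)$ is globally generated. Then $\lambda_{\Theta,v}$ is, up to $O(1)$, the minimum of finitely many functions $-\log\|s\|_v$ with $s\in H^0(A,\cL)\setminus\{0\}$. So we may assume that $\Theta=\mathrm{div}(s)$ and $\lambda_{\Theta,v}=\lambda_v$, as in Section~\ref{sec:curve}.

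Let $(y,q)\in Z_N$, so that $h_Y(q)=N^2\hat h(y)$. When we combine Lemmas \ref{lem:vojta} and \ref{lem:disc}, the terms $h_K(q)$ cancel, and we are left with
\[
w_v\langle\lambda_{o,v}\rangle(q)\le(1+\epsilon N^2)\hat h(y)+O_\epsilon\bigl((\log2N)^2\bigr).
\]
Sum over the Galois stable set $Z_N$ and use Lemma \ref{lem:bezout}. This gives
\[
\sum_{(y,q)\in Z_N}\lambda_{o,v}(q)\le O(\epsilon N^{2g})+O_\epsilon\bigl(N^{2g-2}(\log2N)^2\bigr).
\]
As $\epsilon$ is arbitrary, the left side is $o(N^{2g})$. Put $T_N=C(1+\log^+|N|_v)$. Then Lemma~\ref{lem:move} yields
\begin{equation}\label{eq:far}
\sum_{x\in\Sigma_N\setminus\Theta}\bigl(\lambda_v(x)-T_N\bigr)_+=o(N^{2g}).
\end{equation}
If $v$ is finite, then $T_N=C$ and we are done.

Let $v$ be infinite. The function $\|s\|_v$ is Lipschitz on $A(\C_v)$. For some $\kappa>0$ the function $\|s\|_v^{-\kappa}$ is integrable, so the set $\{\|s\|_v<r\}$ has measure $O(r^\kappa)$. The points of $\Sigma_N$ are the centres of disjoint balls of radius $\asymp1/N$. Hence the proportion of $x\in\Sigma_N$ with $\lambda_v(x)>u$ is $O(e^{-\kappa u}+N^{-\kappa})$. Integrating over $T\le u\le T_N$, we find
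\[
\frac1{N^{2g}}\sum_{x\in\Sigma_N}\bigl(\min\{\lambda_v(x),T_N\}-T\bigr)_+\ll e^{-\kappa T}+N^{-\kappa}\log2N .
\]
Together with \eqref{eq:far}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
The sets $\Sigma_N$ are cosets of $A[N]$, so they equidistribute with respect to $\mu$. As $\Theta$ is closed and has measure zero, the proportion of $\Sigma_N$ lying on it tends to $0$. So the theorem holds for the continuous function $\min\{\lambda,T\}$ in place of $\lambda$. Now let $T\to\infty$ and use Proposition \ref{prop:UIA}.
\end{proof}

The last deduction follows the pattern of \cite{BIR} and \cite{JLoS}.

\begin{proof}[Proof of Corollary \ref{cor:IhA}]
Suppose the set in question is Zariski dense. It then contains a sequence $(x_j)$ that meets each proper subvariety only finitely often. We have $x_j\in\Sigma_{N_j}$ with $N_j\to\infty$, where in case (i) we take $x_0=0$ and $N_j=\mathrm{ord}(x_j)$. In both cases $\hat h(x_j)\to0$ and
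\begin{equation}\label{eq:bigorbit}
[k(x_j):k]\gg N_j^{2g}.
\end{equation}
In case (i) this is the hypothesis. In case (ii) it is Ribet's Kummer theory, in the form of \cite[Theorem 1]{Be}.

Give $\cO(\Theta)$ its canonical adelic metric, and put $\lambda_{\Theta,v}=-\log\|1_\Theta\|_v$. Let $\mu_v$ be the canonical probability measure of $\cL$ on $A_v^{\mathrm{an}}$. By Yuan's theorem \cite[Theorem~3.1]{Yu}, the Galois orbits of the $x_j$ equidistribute with respect to $\mu_v$, for every $v$. By \eqref{eq:bigorbit} and Proposition \ref{prop:UIA}, the function $\lambda_{\Theta,v}$ is uniformly integrable along these orbits. Therefore
\[
\langle\lambda_{\Theta,v}\rangle(x_j)\longrightarrow\int\lambda_{\Theta,v}\,d\mu_v .
\]

After enlarging $S$, both sides vanish for all $v\notin S$. The sum of the left sides, weighted by $w_v$, is the canonical height of $x_j$ for $\cO(\Theta)$. It tends to $0$. Hence
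\[
\sum_vw_v\int\lambda_{\Theta,v}\,d\mu_v=0 .
\]

The arithmetic intersection number of $\cO(\Theta)$ with $g$ copies of $\cL$, all canonically metrized, is zero by homogeneity under $[2]$. So the induction formula \cite[Th\'eor\`eme~4.1]{CLT} shows that $\Theta$ has canonical height zero with respect to $\cL$. The heights of its components are non-negative, so they all vanish. By Zhang's proof of the Bogomolov conjecture \cite{Zh2}, every component is a torsion coset. This is a contradiction.
\end{proof}

\begin{thebibliography}{JLoS}

\bibitem[BIR]{BIR} M.~Baker, S.~Ih, and R.~Rumely, \emph{A finiteness property of torsion points}, Algebra Number Theory \textbf{2} (2008), 217--248.

\bibitem[Be]{Be} D.~Bertrand, \emph{Galois representations and transcendental numbers}, New advances in transcendence theory (Durham, 1986), Cambridge Univ. Press, 1988, 37--55.

\bibitem[BG]{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge Univ. Press, 2006.

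\bibitem[CLT]{CLT} A.~Chambert-Loir and A.~Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier \textbf{59} (2009), 977--1014.

\bibitem[Ch]{Ch} Q.~Cheng, \emph{Small sums of roots of unity: polylogarithmic exceptional sets and conditional separation}, arXiv:2610.27231.

\bibitem[Di]{Di} V.~Dimitrov, \emph{Convergence to the Mahler measure and the distribution of periodic points for algebraic Noetherian $\Z^d$-actions}, arXiv:1611.04664.

\bibitem[DH]{DH} V.~Dimitrov and P.~Habegger, \emph{Galois orbits of torsion points near atoral sets}, arXiv:1909.06051.

\bibitem[Du]{Du} W.~Duke, \emph{A combinatorial problem related to Mahler's measure}, Bull. Lond. Math. Soc. \textbf{39} (2007), 741--748.

\bibitem[El]{El} N.~Elkies, \emph{ABC implies Mordell}, Internat. Math. Res. Notices (1991), no.~7, 99--109.

\bibitem[vF]{vF} M.~van Frankenhuysen, \emph{The ABC conjecture implies Vojta's height inequality for curves}, J. Number Theory \textbf{95} (2002), 289--302.

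\bibitem[GI]{GI} D.~Grant and S.~Ih, \emph{Integral division points on curves}, Compos. Math. \textbf{149} (2013), 2011--2035.

\bibitem[GS]{GS} A.~Granville and H.~M.~Stark, \emph{ABC implies no ``Siegel zeros'' for $L$-functions of characters with negative discriminant}, Invent. Math. \textbf{139} (2000), 509--523.

\bibitem[Ha1]{Ha1} P.~Habegger, \emph{The norm of Gaussian periods}, Q. J. Math. \textbf{69} (2018), 153--182.

\bibitem[Ha2]{Ha2} P.~Habegger, \emph{Diophantine approximations on definable sets}, Selecta Math. \textbf{24} (2018), 1633--1675.

\bibitem[JLaS]{JLaS} R.~de Jong, J.~Laga, and F.~Shokrieh, \emph{On logarithmic equidistribution of torsion points on abelian varieties}, arXiv:2611.35871.

\bibitem[JLoS]{JLoS} R.~de Jong, N.~Looper, and F.~Shokrieh, \emph{Integral torsion points on abelian varieties over function fields}, arXiv:2601.19757.

\bibitem[La]{La} M.~Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. \textbf{78} (1984), 299--327.

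\bibitem[Law]{Law} W.~Lawton, \emph{A problem of Boyd concerning geometric means of polynomials}, J. Number Theory \textbf{16} (1983), 356--362.

\bibitem[LSV]{LSV} D.~Lind, K.~Schmidt, and E.~Verbitskiy, \emph{Homoclinic points, atoral polynomials, and periodic points of algebraic $\Z^d$-actions}, Ergodic Theory Dynam. Systems \textbf{33} (2013), 1060--1081.

\bibitem[OAI]{OAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, December 2026.

\bibitem[Se1]{Se1} J.-P.~Serre, \emph{Local fields}, Grad. Texts in Math. 67, Springer, 1979.

\bibitem[Se2]{Se2} J.-P.~Serre, \emph{R\'esum\'e des cours de 1985--1986}, {\OE}uvres IV, no.~136, Springer, 2000.

\bibitem[Si]{Si} J.~H.~Silverman, \emph{Lower bounds for height functions}, Duke Math. J. \textbf{51} (1984), 395--403.

\bibitem[Yu]{Yu} X.~Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. \textbf{173} (2008), 603--649.

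\bibitem[Zh1]{Zh1} S.~Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. \textbf{8} (1995), 187--221.

\bibitem[Zh2]{Zh2} S.~Zhang, \emph{Equidistribution of small points on abelian varieties}, Ann. of Math. \textbf{147} (1998), 159--165.

\end{thebibliography}

\end{document}
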